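# Branched polymers and collapse in determinant-weighted random planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polyakov's random surface with matter central charge $c$ is discretized by weighting a planar map by $(\det\Delta)^{-c/2}$. Since the 1980s these maps have been predicted to be branched polymers when $c>1$. We prove this for planar maps when $c\ge 6$ and for triangulations when $c\ge 9$. The string susceptibility exponent is $1/2$, the map converges to the continuum random tree, and the surface embedded in $\mathbb R^c$ converges to the integrated super-Brownian excursion. We also show that the prediction is not universal. For $c\ge 8$, quadrangulations collapse onto two vertices of macroscopic degree, and their exponent is $2-c/2$. For large $c$, $p$-angulations are branched polymers if and only if $p$ is odd.

## 1. Introduction

### The model

Let $\tau(M)$ be the number of spanning trees of a planar map $M$. It equals the determinant of the graph Laplacian with one row and column removed. We consider two kinds of ensemble, both allowing loops and multiple edges:

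- rooted planar maps with $n$ edges;
- rooted $p$-angulations of the sphere with $n$ faces, where $p\ge3$, and $n$ is even if $p$ is odd.

Throughout, $s=c/2$, and $M_n$ has law
$$\mathbb P_n(M)=\tau(M)^{-s}/Z_n,\qquad Z_n=\sum_M\tau(M)^{-s}.$$
The string susceptibility exponent is defined by $Z_n\sim C\mu^n n^{\gamma_{\rm str}-2}$.

When $c=d$ is an integer, $\mathbb P_n$ is the marginal of a random surface in $\mathbb R^d$. Sample $M$ together with $\Phi:V(M)\to\mathbb R^d$, vanishing at the root vertex, with density proportional to
$$\exp\Big(-\pi\sum_{xy\in E(M)}|\Phi(x)-\Phi(y)|^2\Big).$$
Integrating out $\Phi$ gives $\tau(M)^{-d/2}$. This is the discretized bosonic string of [ADF, Da85, KKM], with no additional weight on vertex degrees. It is also the discrete definition of Liouville quantum gravity discussed in [GHPR, §2.2] and [APPS]. The supercritical phase is $1<c<25$.

### Previous results

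The branched polymer prediction rests on large-$d$ heuristics [ADFO, BKKM], a renormalization group scenario [Da97], and simulations, which see it for $c\gtrsim5$ [Bo]. A related argument for lattice surfaces [DFJ] assumes unproved scaling hypotheses.

Convergence to the continuum random tree (CRT) has been proved for other models.

- Bhatia, Gwynne and Sung [BGS] proved it for loop-decorated maps built to mimic supercritical Liouville quantum gravity, conditioned to be finite, as the boundary length grows.
- For Fortuin–Kasteleyn maps with $q>4$, Feng [Fe] proved it in infinite volume, and [OA] proves it in finite volume.
- Stufler [St] and Fleurat and Salvy [FlS] proved it for block-weighted maps whose tree of blocks is critical with light tails.

None of these treats the determinant weight. To my knowledge, neither the scaling limit nor $\gamma_{\rm str}$ of $\mathbb P_n$ was rigorously known for any $c>1$.

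### New results

Let $\mathbf e$ be a normalized Brownian excursion and put $d_{\mathbf e}(t,t')=\mathbf e_t+\mathbf e_{t'}-2\min_{[t,t']}\mathbf e$. The CRT is the associated metric quotient of $[0,1]$, equipped with the image of Lebesgue measure.

Given $\mathbf e$, let $\mathsf Z:[0,1]\to\mathbb R^d$ be the continuous centered Gaussian process with $\mathsf Z_0=0$ whose coordinates are independent and have increment variance $d_{\mathbf e}$. Up to scale, its occupation measure is the integrated super-Brownian excursion.

Write $\operatorname{dist}$ for graph distance, $\operatorname{Res}$ for effective resistance, and $\nu_n$ for the normalized degree measure of $M_n$. The constants $c_p$ below are finite and depend only on $p$.

**Theorem 1 (branched polymers).** *Consider planar maps with $c\ge6$, triangulations with $c\ge9$, or $p$-angulations with $p\ge5$ odd and $c\ge c_p$. There are positive constants $C,\mu,\kappa_1,\kappa_2,\kappa_3$ such that the following hold.*

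*(a) $Z_n\sim C\mu^n n^{-3/2}$. Thus $\gamma_{\rm str}=1/2$.*

*(b) $(V(M_n),\kappa_1n^{-1/2}\operatorname{dist},\nu_n)$ converges in law to the CRT in the Gromov–Hausdorff–Prokhorov topology. Moreover, $n^{-1/2}\max|\kappa_1\operatorname{dist}-\kappa_2\operatorname{Res}|\to0$ in probability.*

*(c) If $c=d$ is an integer then, jointly with (b), the image of $\nu_n$ under $\kappa_3n^{-1/4}\Phi$ converges in law to the occupation measure of $\mathsf Z$. Its support converges in the Hausdorff metric to the range of $\mathsf Z$.*

**Theorem 2 (collapse).** *Consider quadrangulations with $c\ge8$, or $p$-angulations with $p\ge6$ even and $c\ge c_p$. There are positive constants $C,C',\mu,m$ such that the following hold.*

*(a) $Z_n\sim C\mu^n n^{-c/2}$. Thus $\gamma_{\rm str}=2-c/2$.*

*(b) With probability tending to one, two vertices of $M_n$ are joined by $(1/m+o(1))n$ parallel edges, and $\operatorname{diam}M_n\le C'\log n$.*

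*(c) The dual of $M_n$, with distances divided by $n$, converges in probability to a circle in the Gromov–Hausdorff topology.*

The CRT has no atoms. So in Theorem 2, no rescaling of $(M_n,\nu_n)$ converges to it. In particular, **for every $c\ge9$, triangulations and quadrangulations with the same central charge lie in different universality classes.** Physicists have described a collapsed phase produced by an additional weight on vertex degrees [BKKM, Bu]. Here the determinant alone produces it.

The thresholds are not claimed to be optimal. In particular, the prediction for planar maps with $1<c<6$ remains open.

### Method

Each map decomposes into a tree of highly connected cores. The difficulty is to exclude a large core. The model has no known exact solution, and the determinant couples all the pieces attached to a core. We decouple them using log-concavity of the determinant. This gives each core an exponential cost, which beats the number of cores. The numerical inequalities needed are all displayed and can be checked by hand.

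## 2. Lower bounds for spanning trees

For a multigraph $H$ with positive edge weights $a_e,b_e$, put
$$Z_H(a,b)=\sum_T\prod_{e\in T}a_e\prod_{e\notin T}b_e,$$
where $T$ runs over maximal spanning forests. The next lemma is a weighted form of an entropy inequality of Anari, Oveis Gharan and Vinzant [AOV], and the proof follows their idea. We use $0^0=1$.

**Lemma 3.** *Let $H$ be planar, and let $\alpha_e=\mathbb P(e\in\mathbf T)$ for some random maximal forest $\mathbf T$. Then*
$$Z_H(a,b)\ge\max\Big\{\prod_e\alpha_e^{-\alpha_e},\ \prod_e(1-\alpha_e)^{-(1-\alpha_e)}\Big\}\prod_e a_e^{\alpha_e}b_e^{1-\alpha_e}.$$

*Proof.* By the matrix-tree theorem, $P(x)=\sum_T\prod_{e\in T}x_e$ is the determinant of a positive semidefinite matrix that is linear in $x\ge0$. Hence $\log P$ is concave and increasing.

Take $x_e=a_e/b_e$. Let $X_e=x_e/\alpha_e$ for $e\in\mathbf T$, and $X_e=0$ otherwise. Since $\mathbb EX\le x$,
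$$\log P(x)\ge\mathbb E\log P(X)=\sum_e\alpha_e\log(x_e/\alpha_e).$$
This is the first bound. Planar duality gives the second. ∎

Put $\Lambda(\alpha)=\beta^{-\beta}$, where $\beta=\min(\alpha,1-\alpha)$.

**Lemma 4.** *Let $H$ be a simple 3-connected planar graph with one edge deleted. There are numbers $\alpha_e\in[1/3,2/3]$, depending only on $H$, such that*
$$Z_H(a,b)\ge\prod_e\Lambda(\alpha_e)\,a_e^{\alpha_e}b_e^{1-\alpha_e}.$$

*Proof.* We use the principal partition of the graphic matroid of $H$. Let $\operatorname{rk}$ be its rank function. Construct $\varnothing=E_0\subsetneq\dots\subsetneq E_k=E(H)$ by choosing each $E_i$ to minimize
$$\alpha_i=\frac{\operatorname{rk}E_i-\operatorname{rk}E_{i-1}}{|E_i|-|E_{i-1}|}.$$
Minimality gives $\alpha_1\le\dots\le\alpha_k$. Since $H$ is simple and planar, $|E_1|\le3\operatorname{rk}E_1$, so $\alpha_1\ge1/3$.

Suppose $(V(H),E_{k-1})$ has $j\ge2$ components. By 3-edge-connectivity of the original graph, at least $3j/2-1$ edges of $H$ join different components. Hence $\alpha_k\le(j-1)/(3j/2-1)\le2/3$. The case $j=1$ is impossible, since $\alpha_k>0$.

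Let $H_i$ be obtained by restricting to $E_i$ and contracting $E_{i-1}$. By minimality, every edge set $F$ of $H_i$ has rank at least $\alpha_i|F|$, with equality for the full set. Edmonds' description of the base polytope [Sc] then gives a random maximal forest of $H_i$ with all marginals equal to $\alpha_i$.

A union of maximal forests of the $H_i$ is a spanning tree of $H$, so $Z_H\ge\prod_iZ_{H_i}$. Apply Lemma 3 to each factor. ∎

## 3. Trees of small pieces

A *piece* is a finite connected multigraph with a root vertex, an integer size $v\ge0$, and a list of $k\ge0$ vertices called *ports*. Ports may repeat. Given a law on pieces, sample one, glue the root of an independent piece to each of its ports, and iterate. Call the resulting graph $G$. Its size is the sum of the sizes of its pieces.

**Proposition 5.** *Assume that:*

- *$k+v+|E|$ has an exponential moment;*
- *$\mathbb Ek=1$, $\sigma^2=\operatorname{Var}k>0$ and $\mathbb Ev>0$;*
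- *with positive probability, some port differs from the root;*
- *$\mathbb P(G\text{ has size }n)\ge\mathrm{const}\cdot n^{-3/2}$ along a sequence of integers $n$.*

*Then, along that sequence, $G$ conditioned to have size $n$ satisfies the conclusions of Theorem 1(b) and (c). Here $\Phi$ is the Gaussian field on $G$.*

The method is standard; see [MM, St]. We give the proof because we need a general notion of size, the resistance metric, and the field.

*Proof.* **Step 1: concentration.** Let $\xi_i$ be i.i.d. and centered, with all moments finite. The bound $\mathbb E|\xi_1+\dots+\xi_j|^q=O(j^{q/2})$ and Markov's inequality give
$$\sum_{j\ge1}\mathbb P\big(|\xi_1+\dots+\xi_j|>(j\vee\sqrt n)^{2/3}\big)=O(n^{-A})\quad\text{for every }A.\tag{1}$$
Events this unlikely remain negligible after conditioning on size $n$.

In depth-first order, the pieces $P_1,\dots,P_N$ are the first terms of an i.i.d. sequence. Apply (1) to $v$, $|E|$, $(k-1)^2$ and $(k-1)^4$. Under the conditioning, $N/n\to1/\mathbb Ev$ in probability, the edges are asymptotically equidistributed along the list, and the empirical second and fourth moments of $k-1$ converge. By a union bound, with high probability every piece has $O(\log n)$ edges and ports.

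**Step 2: the coding walk.** Let $W_j=\sum_{i<j}(k_i-1)$. Condition on the multiset of pieces. By the cycle lemma, their order is a uniform order, cyclically shifted at the first minimum of its walk.

By Step 1 and the invariance principle for exchangeable increments [Bi, Theorem 24.1], the unshifted walk converges after rescaling to a Brownian bridge. Shifting a bridge at its minimum gives an excursion [Ve]. Therefore
$$\big(W_{\lceil Nt\rceil}/(\sigma\sqrt N)\big)_{t}\Longrightarrow\mathbf e\quad\text{in the uniform topology.}\tag{2}$$

Sampling without replacement is dominated in convex order by sampling with replacement [Ho, Theorem 4]. Thus increments of length $l$ of the unshifted walk have fourth moment $O(l^2)$. Kolmogorov's criterion gives tight random variables $K_n$ such that
$$|W_i-W_j|\le K_n\sqrt n\,(|i-j|/n)^{1/6}\quad\text{for all }i,j.\tag{3}$$
The cyclic shift changes $K_n$ by at most a constant factor.

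**Step 3: the metrics.** The ancestral line of a piece in generation $h$ is a list of $h$ pairs $(P,I)$, where $I$ indexes a port of $P$. Without conditioning, the expected number of lines equal to a given list is the product of the probabilities of its pieces. Since $\mathbb Ek=1$, this product is the law of $h$ i.i.d. pairs. So (1) controls additive functionals along all ancestral lines simultaneously.

We use three functionals.

- The first is $k(P)-I$, which has mean $\sigma^2/2$. Its sum along the line of $P_j$ is $W_j$.
- The other two are the distance and the resistance from the root of $P$ to port $I$. Their means $m_{\rm dist},m_{\rm Res}$ are positive.

Let $h_j$ be the generation of $P_j$. By (1) and (2), $\max_jh_j=O_{\mathbb P}(\sqrt n)$. Each of the three sums equals $h_j$ times its mean, up to a uniform error $O_{\mathbb P}(n^{1/3})$.

Both metrics add across cut vertices. For $i\le j$, the last common ancestor of $P_i,P_j$ has generation within one of $\min_{[i,j]}h$. Hence, for $\rho\in\{\operatorname{dist},\operatorname{Res}\}$, uniformly in $x\in P_i$ and $x'\in P_j$,
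$$\rho(x,x')=\frac{2m_\rho}{\sigma^2}\Big(W_i+W_j-2\min_{[i,j]}W\Big)+O_{\mathbb P}(n^{1/3}).\tag{4}$$
Match $t\in(0,1]$ with the vertices of $P_{\lceil Nt\rceil}$. By (2) and (4), this correspondence has vanishing distortion after rescaling. Equidistribution of the edges gives convergence of the measures. This proves (b).

**Step 4: the field.** Given $G$, the coordinates of $\Phi$ are independent centered Gaussian fields with increment variance $\operatorname{Res}/(2\pi)$. Let $x_i$ be the root of $P_i$, and interpolate $i/N\mapsto n^{-1/4}\Phi(x_i)$ linearly. By (2) and (4), the finite-dimensional laws of this process converge to those of a multiple of $\mathsf Z$, jointly with (2).

By (3) and (4), $\operatorname{Res}(x_i,x_j)\le K_n'\sqrt n\,(|i-j|/n)^{1/6}$ with $K'_n$ tight. Gaussian moments and Kolmogorov's criterion now give tightness in the uniform topology.

Every vertex is within resistance $O(\log n)$ of some $x_i$. A union bound shows that the corresponding field differences are all $O_{\mathbb P}(\log n)$. This proves (c). ∎

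## 4. Planar maps with $c\ge6$

### 4.1 Reduction to blocks

A *block* is a rooted nonseparable planar map. The vertex map, the single edge and the single loop count as blocks. Tutte [T63] showed that the number $b_n$ of blocks with $n\ge1$ edges satisfies
$$b_n=\frac{2(3n-3)!}{n!\,(2n-1)!},\qquad\sum_{n\ge1}b_n\Big(\frac4{27}\Big)^n=\frac13,\qquad\sum_{n\ge1}nb_n\Big(\frac4{27}\Big)^n=\frac49.\tag{5}$$
Let $B_n(s)$ be the sum of $\tau^{-s}$ over blocks with $n$ edges, and let $B_s(y)=\sum_{n\ge0}B_n(s)y^n$.

**Proposition 6.** *For every $s\ge3$ there is $y>0$ with $B_s(y)<\infty$ and $\sum_{n\ge1}(2n-1)B_n(s)y^n>1$.*

*Proof of Theorem 1 for planar maps, given Proposition 6.* There is $y_*<y$ at which the last sum equals one. Equivalently, $2y_*B_s'(y_*)=B_s(y_*)$.

A rooted map is uniquely a block with a rooted map inserted in each corner [T63], and $\tau$ is multiplicative over blocks. Regard a block as a piece of size one whose ports are its $2|E|$ corners. Give it probability $y_*^{|E|}\tau^{-s}/B_s(y_*)$. Then $\mathbb Ek=1$, and the law has exponential tails because $y_*<y$.

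A map $M$ with $n$ edges has $2n+1$ pieces and probability $y_*^n\tau(M)^{-s}B_s(y_*)^{-2n-1}$. So conditioning on size $2n+1$ gives $\mathbb P_n$. By the cycle lemma and the local central limit theorem, this size has probability
$$\frac1{2n+1}\,\mathbb P\big(|E(P_1)|+\dots+|E(P_{2n+1})|=n\big)\sim Cn^{-3/2}.$$
This proves (a), and Proposition 5 gives (b) and (c). ∎

### 4.2 Networks

A *network* $N$ is a block with at least two edges whose root edge has been deleted. The endpoints of that edge are its *poles*. Let $|N|$ be its number of edges. Let $f(N)$ count its two-component spanning forests that separate the poles. The original block has $\tau(N)+f(N)$ spanning trees.

Every network has exactly one of the following forms, in a unique way [T63]:

1. a single edge;
2. an ordered series composition of at least two non-series networks;
3. an ordered parallel composition of at least two non-parallel networks;
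4. a rooted 3-connected map $K$, with its root edge $e_0$ deleted and every other edge $e$ replaced by a network $N_e$.

Call the series networks $\mathcal S$, the parallel networks $\mathcal P$, and the rest $\mathcal U$. Duality exchanges $\tau$ with $f$, exchanges $\mathcal S$ with $\mathcal P$, and preserves $\mathcal U$. In case 4,
$$\tau(N)=Z_{K-e_0}\big((\tau(N_e))_e,(f(N_e))_e\big).\tag{6}$$

Put $R(x)=\sum_Kx^{|E(K)|-1}$ and $D=\sum_Ny^{|N|}$. The decomposition gives $D=y+2D^2/(1+D)+R(D)$. By (5), $D=1/4$ at $y=4/27$. Hence
$$R(1/4)=\frac14-\frac4{27}-\frac1{10}=\frac1{540}.\tag{7}$$

Given $u,q,\theta>0$ with $u+q<1$, define $F(a)=F_1(a)F_2(a)$, where
$$F_1(a)=\frac{u^2}{2^a}+\frac{2uq}{(1+\theta)^a}+\frac{q^2}{(2\theta)^a},\qquad F_2(a)=\sum_{k\ge2}(u+q)^{k-2}\Big(\frac2k\Big)^a.$$

**Lemma 7.** *We have $B_s(y)<\infty$ provided that*

*(i) $y+1/540\le u$;*

*(ii) $F(s)\le q$ and $F(0)\le q\theta^{-s}$;*

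*(iii) $\alpha^{s\alpha}\big(u+F(s\alpha)+F(s-s\alpha)\big)\le1/4$ for $\alpha=1/3$ and $\alpha=1/2$.*

*Proof.* The left side of (iii) is log-convex in $\alpha$. Thus, by symmetry,
$$\Lambda(\alpha)^{-s}\big(u+F(s\alpha)+F(s-s\alpha)\big)\le\tfrac14\quad\text{for all }\alpha\in[1/3,2/3].\tag{8}$$
For a class $\mathcal C$ of networks and $0\le a\le s$, put
$$m^L_{\mathcal C}(a)=\sum_{N\in\mathcal C,\ |N|\le L}y^{|N|}\,\tau(N)^{a-s}f(N)^{-a}.$$
By duality, $m^L_{\mathcal P}(a)=m^L_{\mathcal S}(s-a)$ and $m^L_{\mathcal U}(a)=m^L_{\mathcal U}(s-a)$. We prove by induction on $L$ that
$$m^L_{\mathcal S}(a)\le F(a),\qquad m^L_{\mathcal U}(a)\le u\qquad(0\le a\le s).\tag{9}$$
The case $L=0$ is trivial. Assume (9) for $L$. The constituents of a network with at most $L+1$ edges have at most $L$ edges.

*Series networks.* For a series composition of $N_1,\dots,N_k$,
$$\tau=\prod_i\tau(N_i),\qquad f=\sum_i f(N_i)\prod_{j\ne i}\tau(N_j).$$
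Fix the type, $\mathcal U$ or $\mathcal P$, of each constituent. Set $(w_i,\xi_i)=(u,1)$ or $(q,\theta)$ accordingly, and put $w=\prod_iw_i$. Write $\int$ for the sum over constituents of these types with at most $L$ edges each, weighted by $\prod_iy^{|N_i|}$. By (9) and (ii),
$$\int\tau^{-s}\le w,\qquad\int\Big(f(N_i)\prod_{j\ne i}\tau(N_j)\Big)^{-s}\le w\,\xi_i^{-s}.$$

The reverse Minkowski inequality says that $\varphi\mapsto(\int\varphi^{-s})^{-1/s}$ is superadditive on positive functions. So $\int f^{-s}\le w(\sum_i\xi_i)^{-s}$. Hölder's inequality then gives $\int\tau^{a-s}f^{-a}\le w(\sum_i\xi_i)^{-a}$.

The average of the $\xi_i$ is also the average of their pairwise averages. By convexity,
$$\Big(\sum_i\xi_i\Big)^{-a}\le\Big(\frac2k\Big)^a\binom k2^{-1}\sum_{i<j}(\xi_i+\xi_j)^{-a}.$$
Summing over the types gives at most $F_1(a)(u+q)^{k-2}(2/k)^a$. Summing over $k$ gives $m^{L+1}_{\mathcal S}(a)\le F(a)$.

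*Networks with a 3-connected core.* Fix $K$ and apply Lemma 4 to (6). The resulting upper bound on $\tau(N)^{-s}$ factors over the edges of $K-e_0$. By (9) and (8), the sum over each $N_e$ contributes at most $1/4$. By (7) and (i),
$$m^{L+1}_{\mathcal U}(0)\le y+R(1/4)\le u.$$
Duality gives the same bound at $a=s$, and Hölder's inequality gives it for $0<a<s$. This proves (9).

Letting $L\to\infty$, we obtain $B_s(y)\le1+2y+y\big(u+F(0)+F(s)\big)$. ∎

### 4.3 Proof of Proposition 6

We apply Lemma 7 twice. With $z=u+q$, we use the bound
$$F_2(a)\le1+z(2/3)^a+z^2\,2^{-a}+\frac{z^3(2/5)^a}{1-z}.$$
The entries of the next two tables are upper bounds.

**First application.** Take $s=3$ and $(y,u,q,\theta)=(0.435,\ 0.437,\ 0.048,\ 0.47)$.

| $a$ | 0 | 1 | 3/2 | 2 | 3 |
|---|---|---|---|---|---|
| $F_1$ | 0.2353 | 0.1265 | 0.0936 | 0.0698 | 0.0399 |
| $F_2$ | 1.95 | 1.53 | 1.41 | 1.31 | 1.19 |
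| $F$ | 0.459 | 0.194 | 0.132 | 0.092 | 0.0475 |

Condition (i) is clear, and (ii) holds because $q\theta^{-3}>0.462$. The two quantities in (iii) are at most $0.723/3=0.241$ and $0.701/2^{3/2}<0.248$. So $B_3(0.435)<\infty$.

**Second application.** Take $s=4$ and $(y,u,q,\theta)=(0.5,\ 0.502,\ 0.048,\ 0.5)$.

| $a$ | 0 | 1 | 2 | 4 |
|---|---|---|---|---|
| $F_1$ | 0.3025 | 0.1605 | 0.0868 | 0.0276 |
| $F_2$ | 2.23 | 1.67 | 1.38 | 1.14 |
| $F$ | 0.675 | 0.269 | 0.120 | 0.032 |

Conditions (i) and (ii) hold, since $q\theta^{-4}=0.768$. Here $F$ is decreasing, and $\alpha^{4\alpha}\le1/4$ at both values of $\alpha$. Thus (iii) follows from $u+F(1)+F(2)<1$. So $B_4(1/2)<\infty$.

**The case $s\ge4$.** Take $y=1/2$. Then $B_s(y)\le B_4(y)<\infty$. In the sum in Proposition 6, the term $n=1$ equals one and the other terms are positive.

**The case $3\le s\le4$.** Take $y=0.435^{4-s}\,0.5^{s-3}$. Hölder's inequality gives $B_s(y)<\infty$.

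For the lower bound, let $t_n=B_n(-1)$ be the number of blocks with $n$ edges and a marked spanning tree. Jensen's inequality gives $B_n(s)\ge b_n(b_n/t_n)^s$. The $t_n$ are determined by the block equation $M(z)=B_{-1}(zM(z)^2)$, where $M(z)=\sum_n\mathrm{Cat}_n\mathrm{Cat}_{n+1}z^n$ counts maps with a marked spanning tree [Mu].

In the next table, $w_n$ is a lower bound for $(2n-1)b_n(b_n/t_n)^3\,0.435^n$, and $e_n$ is a lower bound for $n\log(0.5/0.435)-\log(t_n/b_n)$.

| $n$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|
| $b_n$ | 2 | 1 | 2 | 6 | 22 | 91 | 408 |
| $t_n$ | 2 | 2 | 6 | 28 | 160 | 1036 | 7294 |
| $w_n$ | 0.87 | 0.0709 | 0.0304 | 0.0147 | 0.0080 | 0.0045 | 0.0027 |
| $e_n$ | 0.139 | −0.42 | −0.69 | −0.99 | −1.29 | −1.60 | −1.91 |

We have $\sum w_n=1.0012$ and $\sum w_ne_n>0.03$. Using $e^x\ge1+x$,
$$\sum_{n\ge1}(2n-1)B_n(s)y^n\ge\sum_{n\le7}w_n\exp\big((s-3)e_n\big)\ge1.0012.\qquad∎$$

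## 5. A decomposition of $p$-angulations

From now on we work with the dual maps. They are $p$-regular, have $n$ vertices, and have the same $\tau$. We assume $s\ge9/2$ if $p=3$, $s\ge4$ if $p=4$, and $s$ sufficiently large if $p\ge5$.

### 5.1 Beads, chains and cores

We allow *legs*, which are dangling half-edges. They count toward vertex degrees but are otherwise ignored. A *component* is a bridgeless $p$-regular planar map, possibly with legs. Two edges belong to the same *class* if they separate the same two faces, that is, if their duals are parallel.

Take a component with an oriented root edge that is alone in its class, and cut that edge into two *ends*. We call the result a *bead*. For a bead $\beta$, let $v(\beta)$ and $l(\beta)$ be its numbers of vertices and legs. Let $r(\beta)\le v(\beta)-1$ be the resistance between the vertices carrying its ends.

Cutting all $j$ edges of a class leaves $j$ beads in cyclic order. Thus edge-rooted components correspond bijectively to nonempty sequences of beads, which we call *necklaces*. We have
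$$\tau(\text{necklace }\beta_1,\dots,\beta_j)=\Big(\sum_i(1+r(\beta_i))\Big)\prod_i\tau(\beta_i).\tag{10}$$

A *chain* consists of $j\ge0$ beads joined in series with $j+1$ edges. Its resistance is at least $j+1$. A *core* is a 3-edge-connected edge-rooted component; a single vertex is allowed.

Every bead arises uniquely from a core $K$ by cutting the root edge $e_0$ and replacing each other edge by a chain. This is the dual of the classical reduction of a loopless map to a simple map. There, the regions that are bounded by two parallel edges and avoid the root edge are collapsed to single edges. The maximal such regions have disjoint interiors, which gives uniqueness.

The beads in these chains are the *children* of $\beta$. If the chain on $e$ has resistance $r_e$, then
$$\tau(\beta)=Z_{K-e_0}(1,r)\prod_{\text{children }\beta'}\tau(\beta').\tag{11}$$

We need two enumerations due to Tutte [T62, T63].

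- For $p=4$, cores with $k$ vertices and no legs are dual to rooted simple quadrangulations. There are $b_k$ of them. They are 4-edge-connected, since all their cuts are even.
- For $p=3$, there are two one-vertex cores, each consisting of the root loop and a leg. Every other core has no legs and is dual to a rooted simple triangulation. The number with $2k$ vertices is $\ell_k=\frac{2(4k-3)!}{k!(3k-1)!}$. Since $\ell_1=1$ and $\ell_{k+1}/\ell_k\le256/27$, we have $\ell_k\le10^{k-1}$.

**Lemma 8.** *Let $K$ be a core with $v$ vertices, with no legs if $p=4$. For every edge $e_1\ne e_0$ and all $r_e\ge1$,*
$$Z_{K-e_0}(1,r)\ge\chi(K)\,r_{e_1}^{2\omega}\prod_{e\ne e_0,e_1}r_e^{\omega},$$
*where*
$$(\omega,\chi(K))=\begin{cases}(1/3,\ 3^{v/2}2^{-2/3})&p=3,\\(1/2,\ 2^{v-1})&p=4,\\(1/3,\ (3/2)^{v-1})&p\ge5.\end{cases}$$

If $e_0$ is the only edge of $K$, we instead put $\chi(K)=1$.

*Proof.* By the Tutte–Nash-Williams theorem [Sc], a multigraph has $k$ edge-disjoint spanning trees if every partition of its vertices into $j$ parts is crossed by at least $k(j-1)$ edges.

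For $p=4$, this shows that $K-e_0-e_1$ contains two disjoint spanning trees. They use all its $2v-2$ edges. Apply Lemma 3 with $\alpha_{e_1}=0$ and all other marginals $1/2$.

For $p\ne4$, delete $e_0$, keep $e_1$, and double all other edges. A partition into $j$ parts is now crossed by at least $3j-3$ edges, so there are three disjoint spanning trees. Choosing one uniformly gives $\alpha_{e_1}\le1/3$, $\alpha_e\le2/3$ and $\sum_e\alpha_e=v-1$.

For $p\ge5$, use the first bound of Lemma 3. For $p=3$, counting edges forces equality in all these marginal bounds, and we use the second bound. ∎

The larger exponent on the freely chosen edge $e_1$ is what makes the following estimate work.

### 5.2 The main estimate

Give a bead the weight $w(\beta)=g^{v(\beta)}t^{l(\beta)}\tau(\beta)^{-s}$. Call $(g,t)$ *admissible* if $0<g\le1/2$, $t\ge0$, $gt^{p-2}\le1$, and $t=0$ when $p$ is even.

Let $\beta'$ be a descendant of $\beta$, possibly $\beta$ itself. Let $D(\beta,\beta')$ be the total number of vertices in the cores along the line from $\beta$ to $\beta'$, both included. For a family $\mathcal F$ of beads and $\lambda>1$, put
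$$\Sigma_{\mathcal F}=\sum_{\beta\in\mathcal F}w(\beta),\qquad H_{\mathcal F}=\sum_{\beta\in\mathcal F}w(\beta)\sum_{\beta'}\lambda^{D(\beta,\beta')}.$$
Each vertex of $\beta$ lies in the core of exactly one descendant. Hence
$$\sum_{\beta\in\mathcal F}w(\beta)v(\beta)\le H_{\mathcal F}/\log\lambda.\tag{12}$$

We use two families, each with a ceiling $\bar\Sigma$:

- all beads, with $\bar\Sigma=1$; for this family we drop the subscript;
- for even $p$, the family $\mathcal F_L$ of beads in which every chain, at every depth, has at most $L$ beads. Here $\bar\Sigma=1+\delta_L$, where $\delta_L=(\log L)/(2L)$.

**Lemma 9.** *Let $(g,t)$ be admissible. There are $\lambda>1$ and $\varepsilon_0,C>0$ such that the following holds for either family, uniformly in all large $L$. If $\Sigma_{\mathcal F}(g,t)\le\bar\Sigma-\delta$ with $0\le\delta\le1$, then*
$$H_{\mathcal F}(g,t)\le C,\qquad\Sigma_{\mathcal F}(xg,xt)\le\bar\Sigma-\delta/2\quad\text{for }x=1+\varepsilon_0\delta.$$

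*Proof.* **The sum over cores.** Define
$$A(X)=\sum_K(\lambda^2g)^{v(K)}(\lambda t)^{l(K)}\chi(K)^{-s}X^{|E(K)|-1}.$$
We claim that, for $\lambda$ close to one, there are numbers
$$X>\sum_{j\ge0}(j+1)^{-\omega s},\qquad Y>\sum_{j\ge1}j(j+1)^{-2\omega s}\tag{13}$$
with $A(X)<\infty$ and $YA'(X)\le1/2$.

For $p=4$, take $X=2>\zeta(2)$ and $Y=1/8>\zeta(3)-\zeta(4)$. Put $h=\lambda^2g/4$. For $\lambda$ close to one, $h\le4/27$. By (5),
$$YA'(X)\le\frac12\sum_{k\ge1}(2k-1)b_kh^k\le\frac5{18}.$$

For $p=3$, take $X=3>\zeta(3/2)$ and $Y=1/2>\zeta(2)-\zeta(3)$. Put $h=\lambda^4g^2/3^{3/2}$. For $\lambda$ close to one, $h\le1/20$. Then
$$YA'(X)\le\frac49\sum_{k\ge1}(3k-1)10^{k-1}h^k\le\frac29.$$

For $p\ge5$, take $X=2$ and $\lambda^p\le2$. Each vertex, together with its legs, has weight at most $2$. There are at most exponentially many cores with $v$ vertices, and each has at most $pv/2$ edges. Since $\chi(K)=(3/2)^{v-1}$, both $A(2)$ and $A'(2)$ stay bounded as $s\to\infty$, uniformly in admissible $(g,t)$. The sums in (13) tend to $1$ and $0$. So the claim holds for all large $s$. This defines $c_p$, which we take to be at least $12$.

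**The bound on $H$.** First restrict $\mathcal F$ to beads with a bounded number of vertices. This family is finite and closed under taking children. The restriction is removed at the end by monotone convergence.

Evaluate the weights at $(xg,xt)$, where $1\le x\le\lambda$, and suppose that $\Sigma_{\mathcal F}\le\bar\Sigma$ there. Summing over the permitted chain lengths, we have
$$\sum_j\Sigma_{\mathcal F}^{\,j}(j+1)^{-\omega s}\le X,\qquad\sum_jj\,\Sigma_{\mathcal F}^{\,j-1}(j+1)^{-2\omega s}\le Y.$$
For the first family this is immediate from (13). For the second it follows, for large $L$, by dominated convergence. Indeed $\omega s\ge2$ when $p$ is even, and
$$(1+\delta_L)^j\le2\sqrt{j+1}\qquad(j\le L).\tag{14}$$

By (11) and Lemma 8, the terms of $H_{\mathcal F}$ with $\beta'=\beta$ sum to at most $A(X)$. In every other term, $\beta'$ descends from a child lying on some edge of the core. Choose that edge as $e_1$ in Lemma 8. Its chain contributes at most $YH_{\mathcal F}$, and each other chain contributes at most $X$. Summing over $K$ and $e_1$ gives
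$$H_{\mathcal F}\le A(X)+YA'(X)H_{\mathcal F}.$$
So $H_{\mathcal F}\le2A(X)$.

**The bound on $\Sigma$.** We have $v(\beta)+l(\beta)\le p\,v(\beta)$. By (12),
$$\frac{d}{dx}\Sigma_{\mathcal F}(xg,xt)\le C_1:=\frac{2pA(X)}{\log\lambda}$$
as long as $1\le x\le\lambda$ and $\Sigma_{\mathcal F}\le\bar\Sigma$. The second assertion follows by continuity, with $\varepsilon_0=\min(\lambda-1,\,1/(2C_1))$. ∎

## 6. Odd $p$: completion of Theorem 1

Let $T(g)=\sum g^v\tau^{-s}$, summed over $p$-regular planar maps with exactly one leg. Cutting every bridge into two legs gives
$$T=\Psi(g,T),\qquad\Psi(g,t)=\sum g^vt^k\tau^{-s},$$
where the last sum runs over components with a root leg and $k$ other legs.

**The critical point is admissible.** Let $g_*$ be the radius of convergence of $T$. It is positive, because the number of maps grows only exponentially. Let $t_*=T(g_*)$.

One-vertex components contribute at least $g$, $gt^2$ and $gt^{p-1}$ to the corresponding terms of $\Psi$. From $T\ge g+gT^2$ we get $g_*\le1/2$ and $t_*<\infty$. For $g<g_*$, the identity $T'=\Psi_g+\Psi_tT'$ gives $\Psi_t<1$. By monotone convergence,
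$$\Psi_t(g_*,t_*)\le1.\tag{15}$$
In particular, $(g_*,t_*)$ is admissible.

**Planarity gives a gap.** The series $\Psi_t$ counts components with a root leg and a second marked leg. Every bead is such an object, with its ends read as legs, and these two legs lie in the same face.

Now take a cycle of length two with one leg inside and one outside, and add $(p-3)/2$ loops at each vertex. This component is counted by $\Psi_t$ but is not a bead. So (15) gives
$$\Sigma(g_*,t_*)\le1-2^{-s}g_*^2.$$
By Lemma 9, $\Sigma(xg_*,xt_*)<1$ for some $x>1$.

By (10), the series $\mathcal N(g,t)$ of edge-rooted components is at most $\Sigma/(1-\Sigma)$. Every component with an edge can be rooted at an edge, so $\Psi\le gt^{p-1}+\partial_t\mathcal N$. Therefore both $\mathcal N$ and $\Psi$ converge in a neighborhood of $(g_*,t_*)$.

If (15) were strict, the implicit function theorem would continue $T$ analytically past $g_*$. This contradicts Pringsheim's theorem. So $\Psi_t(g_*,t_*)=1$.

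**Maps with one leg.** The series $T$ is odd, and all its odd coefficients are positive, as binary trees decorated with loops show.

We use the smooth implicit-function theorem [FS, Theorem VII.3]. It gives coefficient asymptotics $C\rho^{-n}n^{-3/2}$ for an aperiodic solution of a positive nonlinear equation $y=G(z,y)$, provided that $G=y$ and $G_y=1$ at a point inside the domain of convergence of $G$. Apply it to $T(g)/g$, minus its constant term, as a series in $g^2$. We obtain
$$[g^n]T\sim Cg_*^{-n}n^{-3/2}\qquad(n\text{ odd}).\tag{16}$$

Give a leg-rooted component the probability $g_*^vt_*^{k-1}\tau^{-s}$. This law has exponential tails, and $\mathbb Ek=\Psi_t(g_*,t_*)=1$.

Associate to the component a piece of size $v$. Its graph is the dual of the component, with one extra loop for the root leg. Its root and ports are the faces containing the corresponding legs. Joining components by bridges is dual to gluing these pieces. The two-cycle above has a port different from its root.

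A one-legged map with $n$ vertices is generated with probability $g_*^n\tau^{-s}/t_*$. By (16), Proposition 5 applies to its dual.

**The root.** In a rooted $p$-regular map, the root half-edge lies in one component. The series of components rooted at a half-edge is $\mathcal N+t\Psi$, which converges near $(g_*,t_*)$. Sample such a component with probability proportional to $g_*^vt_*^k\tau^{-s}$, where $k$ now counts all its legs. Attach an independent one-legged map to each leg, with sizes $S_1,\dots,S_k$.

Conditioning on $v+S_1+\dots+S_k=n$ gives $\mathbb P_n$. The probability of this event is a constant times $Z_ng_*^n$.

Fix $k\ge1$, and let $j\to\infty$ with $j\equiv k\pmod2$. By (16),
$$\mathbb P(S_1+\dots+S_k=j)\sim kC'j^{-3/2},$$
and given this event, the sum of all summands but the largest is tight. Since some summand is at least $j/k$, the same probability is $O(k^{5/2}j^{-3/2})$ uniformly in $k$ and $j$.

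The root component has exponential tails, so dominated convergence gives Theorem 1(a). It also shows that, under $\mathbb P_n$, one attached map contains all but $O_{\mathbb P}(1)$ of the vertices. Given its size, this map has the one-legged law. The bounded remainder affects neither (b) nor (c). This completes the proof of Theorem 1. ∎

## 7. Even $p$: proof of Theorem 2

A graph with even degrees has no bridges. So $t=0$, and every rooted $p$-regular map is a necklace.

**Beads form a probability law.** Let $g_*=\sup\{g:\Sigma(g,0)\le1\}$, which is positive. There are at least two one-vertex beads, so $g_*\le1/2$.

Monotone convergence gives $\Sigma(g_*,0)\le1$. A strict inequality would, by Lemma 9, contradict the definition of $g_*$. Thus $w$ is a probability law at $g_*$. By Lemma 9 and (12), $H<\infty$ and $m:=\mathbb E\,v(\beta)<\infty$.

Sample i.i.d. beads from this law. Let $u_n$ be the probability that some initial segment has exactly $n$ vertices. The renewal theorem gives $u_n\to1/m$. Let $\mathbb Q_n$ be the conditional law of the resulting necklace.

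Let $J$ be the number of beads of the necklace, which is also the size of the class of the root edge. Put $\varrho=\sum_{i\le J}(1+r(\beta_i))$, so that $J\le\varrho\le n$. By (10), for every event $\mathcal E$,
$$Z_ng_*^n\,\mathbb P_n(\mathcal E)=u_n\,\mathbb E_{\mathbb Q_n}\big[\varrho^{-s}\mathbf 1_{\mathcal E}\big].\tag{17}$$
In particular,
$$Z_ng_*^n\ge u_nn^{-s}.\tag{18}$$

**There is a macroscopic class.** If all classes have at most $L$ edges, the map is a necklace of at most $L$ beads from $\mathcal F_L$. Lemma 9 with $\delta=\delta_L$ gives $\Sigma_{\mathcal F_L}\le1+\delta_L$ at $g=(1+\varepsilon_0\delta_L)g_*$.

By (10) and (14), the total weight of these necklaces at this $g$ is at most $\sum_{j=1}^L(1+\delta_L)^jj^{-s}=O(1)$. Take $L=\lfloor\varepsilon n\rfloor$ and use (18):
$$\mathbb P_n(\text{all classes have at most }\varepsilon n\text{ edges})\le Cn^s(1+\varepsilon_0\delta_L)^{-n}=n^{s-\varepsilon_0/(2\varepsilon)+o(1)}.\tag{19}$$
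Fix $\varepsilon<1/m$ so small that this tends to zero.

**Its structure.** The conditioning that defines $\mathbb Q_n$ has probability bounded below. Put $\bar r=\mathbb E(1+r(\beta))$. By the strong law of large numbers, the following hold in $\mathbb Q_n$-probability:

- $J/n\to1/m$ and $\varrho/n\to\bar r/m$;
- the largest bead has $o(n)$ vertices;
- the necklace, with distances divided by $n$, converges to a circle of deterministic positive length.

The last statement follows from the second, together with the law of large numbers for the end-to-end distances of the beads.

Let $\mathcal G_n$ be the event that the necklace of *some* class has these properties, with tolerances tending to zero so slowly that $\mathbb Q_n(\mathcal G_n)\to1$. This event does not depend on the root.

By (17) and (18), $d\mathbb P_n/d\mathbb Q_n\le\varepsilon^{-s}$ on $\{J\ge\varepsilon n\}$. Under $\mathbb P_n$, given the unrooted map, the root is uniform among its $pn/2$ edges. With (19), this gives
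$$\mathbb P_n(\mathcal G_n^c)\le o(1)+\frac p{2\varepsilon}\,\mathbb P_n(\mathcal G_n^c,\ J\ge\varepsilon n)\le o(1)+\frac p{2\varepsilon^{s+1}}\,\mathbb Q_n(\mathcal G_n^c)\longrightarrow0.$$
A class is dual to a family of parallel edges. So this proves (c) and the first part of (b).

**The partition function.** On $\mathcal G_n$, every other class lies within one bead and so has $o(n)$ edges. Hence $\mathbb P_n(J\ge\varepsilon n)\to2/(pm)$. Applying (17) to this event gives
$$Z_ng_*^n\sim\frac p2\Big(\frac{\bar r\,n}{m}\Big)^{-s},$$
which is (a).

**The diameter.** Let $D_{\max}$ be the largest value of $D(\beta,\beta')$ over beads $\beta$ of the necklace and their descendants $\beta'$. By (10) and (18),
$$\mathbb E_n\big[\lambda^{D_{\max}}\big]\le Cn^sH\sum_{j\ge1}j^{1-s}=O(n^s).$$
So $D_{\max}=O(\log n)$ with probability tending to one.

The dual of a core with $v$ vertices is a connected graph with $pv/2$ edges. Its vertices are vertices of $M_n$, and its adjacencies hold in $M_n$. It shares a vertex with the dual core of its parent or, for a bead of the necklace, contains the root vertex of $M_n$. These dual cores cover $V(M_n)$. Therefore $\operatorname{diam}M_n\le pD_{\max}$, which completes the proof of Theorem 2. ∎

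## References

[ADF] J. Ambjørn, B. Durhuus, J. Fröhlich, *Diseases of triangulated random surface models, and possible cures*, Nucl. Phys. B 257 (1985).

[ADFO] J. Ambjørn, B. Durhuus, J. Fröhlich, P. Orland, *The appearance of critical dimensions in regulated string theories*, Nucl. Phys. B 270 (1986).

[AOV] N. Anari, S. Oveis Gharan, C. Vinzant, *Log-concave polynomials I: Entropy and a deterministic approximation algorithm for counting bases of matroids*, arXiv:1807.00929.

[APPS] M. Ang, M. Park, J. Pfeffer, S. Sheffield, *Brownian loops and the central charge of a Liouville random surface*, arXiv:2005.11845.

[BGS] M. Bhatia, E. Gwynne, J. Sung, *Area measures and branched polymers in supercritical Liouville quantum gravity*, arXiv:2410.12693.

[Bi] P. Billingsley, *Convergence of Probability Measures*, Wiley, 1968.

[BKKM] D. Boulatov, V. Kazakov, I. Kostov, A. Migdal, *Analytical and numerical study of a model of dynamically triangulated random surfaces*, Nucl. Phys. B 275 (1986).

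[Bo] M. Bowick, *Random surfaces and lattice gravity*, arXiv:hep-lat/9710005.

[Bu] Z. Burda, *Lattice models of random geometries*, arXiv:hep-lat/9712007.

[Da85] F. David, *A model of random surfaces with non-trivial critical behaviour*, Nucl. Phys. B 257 (1985).

[Da97] F. David, *A scenario for the $c>1$ barrier in non-critical bosonic strings*, Nucl. Phys. B 487 (1997).

[DFJ] B. Durhuus, J. Fröhlich, T. Jónsson, *Critical behaviour in a model of planar random surfaces*, Nucl. Phys. B 240 (1984).

[Fe] Y. Feng, *Triviality of critical Fortuin–Kasteleyn decorated planar maps for $q>4$*, preprint, 2023.

[FlS] W. Fleurat, Z. Salvy, *A phase transition in block-weighted random maps*, arXiv:2302.01723.

[FS] P. Flajolet, R. Sedgewick, *Analytic Combinatorics*, Cambridge University Press, 2009.

[GHPR] E. Gwynne, N. Holden, J. Pfeffer, G. Remy, *Liouville quantum gravity with matter central charge in $(1,25)$: a probabilistic approach*, arXiv:1903.09111.

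[Ho] W. Hoeffding, *Probability inequalities for sums of bounded random variables*, J. Amer. Statist. Assoc. 58 (1963).

[KKM] V. Kazakov, I. Kostov, A. Migdal, *Critical properties of randomly triangulated planar random surfaces*, Phys. Lett. B 157 (1985).

[MM] J.-F. Marckert, A. Mokkadem, *The depth first processes of Galton–Watson trees converge to the same Brownian excursion*, Ann. Probab. 31 (2003).

[Mu] R. Mullin, *On the enumeration of tree-rooted maps*, Canad. J. Math. 19 (1967).

[OA] OpenAI, *Brownian continuum random tree limits of finite Fortuin–Kasteleyn maps above four*, preprint, github.com/openai/math, 2026.

[Sc] A. Schrijver, *Combinatorial Optimization: Polyhedra and Efficiency*, Springer, 2003.

[St] B. Stufler, *Limits of random tree-like discrete structures*, Probab. Surveys 17 (2020).

[T62] W. T. Tutte, *A census of planar triangulations*, Canad. J. Math. 14 (1962).

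[T63] W. T. Tutte, *A census of planar maps*, Canad. J. Math. 15 (1963).

[Ve] W. Vervaat, *A relation between Brownian bridge and Brownian excursion*, Ann. Probab. 7 (1979).
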